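\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cpk}{\mathbb{CP}^2}
\newcommand{\cpkk}{\overline{\mathbb{CP}}{}^2}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\coker}{\operatorname{coker}}

\begin{document}

\title[Definite four-manifolds with nilpotent fundamental group]{Definite four-manifolds with finite nilpotent fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every finite nilpotent group $G$ we show that the smooth, closed, negative definite four-manifolds with fundamental group $G$ are, up to homeomorphism, the blow-ups of finitely many manifolds. For the trivial group this is the theorem of Donaldson and Freedman. Whenever $H_2(G)\neq 0$ the statement fails for topological manifolds, even for those with diagonal intersection form and vanishing Kirby--Siebenmann invariant. The new smoothing obstruction comes from the monopole map of a covering space and the Segal conjecture.
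\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

Levine, Lidman and Piccirillo \cite{LLP} found the first exotic pair of closed definite four-manifolds; its fundamental group is $\Z/2\Z$. Stipsicz and Szab\'o \cite{SS1,SS2} then showed that every smoothable definite four-manifold with this group and with $b_2>0$ has infinitely many smooth structures. Examples with other groups followed in \cite{BSS,HNP,CT}, and consequences of the recently announced exotic four-spheres are discussed in \cite{AP}.

A statement about every smoothable manifold requires a list of these manifolds. By Donaldson \cite{Do1} and Freedman \cite{Fr}, the simply connected negative definite ones are homeomorphic to blow-ups of $S^4$. For $\Z/2\Z$ they are the blow-ups of two rational homology spheres \cite{SS2}. Similar lists for all finite cyclic groups follow from \cite{Do2} and the classification of Hambleton and Kreck \cite{HK2}. For other groups the intersection form is far from determining the manifold. Our main result is that a finite list exists nonetheless, provided the group is nilpotent.

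\begin{thm}\label{thm:main}
Let $G$ be a finite nilpotent group. There is a finite set of smooth four-manifolds $\{X_1,\dots,X_r\}$ such that every smooth, closed, oriented, negative definite four-manifold with fundamental group $G$ is homeomorphic to $X_i\# k\cpkk$ for some $i$ and some $k\geq 0$.
\end{thm}

The proof has a gauge theoretic half and an arithmetic half. To state them, put $H(X)=H_2(X;\Z)/\mathrm{Tors}$, and call an element of $H(X)$ \emph{spherical} if it comes from $\pi_2(X)$. If $X$ is smooth and negative definite, then by \cite{Do2} the lattice $H(X)$ has a basis $E_1,\dots,E_b$ with $E_i\cdot E_j=-\delta_{ij}$. Such a basis is unique up to order and signs. Whenever it exists, we define
\[
\nu(X)=\#\{i : E_i \text{ is not spherical}\}.
\]
This is a homotopy invariant, and blowing up does not change it.

\begin{thm}\label{thm:nu}
For every finite nilpotent group $G$ there is a constant $C(G)$ such that $\nu(X)\leq C(G)$ for all smooth, closed, negative definite four-manifolds $X$ with $\pi_1(X)=G$.
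\end{thm}

\begin{thm}\label{thm:split}
For every finite group $G$ there is a constant $m(G)$ such that each smooth, closed, negative definite four-manifold $X$ with $\pi_1(X)=G$ is homeomorphic to $X_0\# k\cpkk$, for a topological manifold $X_0$ with $b_2(X_0)\leq \nu(X)+m(G)$.
\end{thm}

\begin{rem}\label{rem:groups}
Nilpotency is used only to ensure that $H_2(G)\to H_2(G_{\mathrm{nil}})$ is injective, where $G_{\mathrm{nil}}$ is the largest nilpotent quotient of $G$. Theorems~\ref{thm:main} and~\ref{thm:nu} therefore also hold for dihedral groups, and for all finite groups with $H_2(G)=0$.
\end{rem}

Theorem~\ref{thm:nu} is a smoothing obstruction which is not implied by the diagonalization theorem:

\begin{thm}\label{thm:top}
Let $G$ be a finite group with $H_2(G)\neq 0$. There are closed, negative definite topological four-manifolds with fundamental group $G$, diagonal intersection form, vanishing Kirby--Siebenmann invariant and arbitrarily large $\nu$.
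\end{thm}

In the case $\pi_1=\Z$, non-smoothable manifolds with diagonal form were found in \cite{FHMT} by applying Donaldson's theorem to finite covers. For finite $\pi_1$ this is not possible, since all proper connected covers are indefinite.

For the smallest group with $H_2(G)\neq0$ we determine the best constant.

\begin{thm}\label{thm:klein}
If $X$ is smooth, closed and negative definite with $\pi_1(X)=(\Z/2\Z)^2$, then $\nu(X)$ is $0$ or $4$. In the second case the universal cover of $X$ has an odd Seiberg--Witten invariant.
\end{thm}

The value $4$ is attained by Hitchin's free quotient of the $K3$ surface \cite{Hi}: it is negative definite with $b_2=4$, and its spherical classes have even square. Consequently no smooth structure on any blow-up of this manifold has a metric of positive scalar curvature.

Let $\mathcal M_b(G)$ be the set of oriented homeomorphism types of smooth, closed, negative definite four-manifolds with $\pi_1=G$ and $b_2=b$. By Theorem~\ref{thm:main}, for large $b$ blowing up is a surjection of finite sets $\mathcal M_b(G)\to\mathcal M_{b+1}(G)$. This gives

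\begin{cor}
For a finite nilpotent group $G$ and all large $b$, blowing up is a bijection $\mathcal M_b(G)\to\mathcal M_{b+1}(G)$. \qed
\end{cor}

Several questions are not settled here. We do not know whether Theorem~\ref{thm:main} holds for all finite groups, for instance for $A_4$; by Theorem~\ref{thm:split} only the bound on $\nu$ is missing. Our argument gives no explicit value of $C(G)$ in general. Finally, our decompositions are topological. They cannot always be realized smoothly, as the irreducible examples with $\pi_1=\Z/2\Z$ and $b_2\leq4$ in \cite{SS1,SS2,BSS2} show. The question raised in \cite{SS2}, whether irreducible examples exist for $b_2>4$, remains open.

Section~\ref{sec:background} collects the results we quote. Theorems~\ref{thm:nu} and~\ref{thm:klein} are proved in Section~\ref{sec:gauge}. Section~\ref{sec:split} contains the proofs of Theorems~\ref{thm:split} and~\ref{thm:top}, and finally of Theorem~\ref{thm:main}.

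\section{Background}
\label{sec:background}

Unless stated otherwise, four-manifolds are closed, connected and oriented, and homeomorphisms preserve orientation. Throughout, $X$ is a four-manifold with finite fundamental group $G$.

\subsection{The equivariant intersection form}
Let $h\colon\pi_2(X)\to H(X)$ be induced by the Hurewicz map. Hopf's exact sequence $\pi_2(X)\to H_2(X)\to H_2(G)\to0$ shows that
\begin{equation}\label{eq:hopf}
\coker h=H_2(G)/\operatorname{im}\big(\mathrm{Tors}\,H_2(X)\big).
\end{equation}
In particular $\coker h$ is annihilated by $|G|$.

Let $\Lambda=\Z[G]$, with involution $\bar g=g^{-1}$, augmentation $\varepsilon$ and augmentation ideal $I$. We write $\tr\beta=\beta+\bar\beta$. On $\pi_2(X)=H_2(\widetilde X)$ we have the hermitian form
\[
\lambda(x,y)=\sum_{g\in G}(x\cdot gy)\,g ,
\]
which is $\Lambda$-linear in $x$. It is nonsingular, because the intersection form of $\widetilde X$ is unimodular. We have $h(rx)=\varepsilon(r)h(x)$ and $\varepsilon\lambda(x,y)=h(x)\cdot h(y)$. Representing $x$ by an immersed sphere shows that $\lambda(x,x)\in\Z+\tr\Lambda$, and hence
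\begin{equation}\label{eq:wall}
\lambda(x,x)-h(x)^2\in\tr I .
\end{equation}

For a finite group $P$ let $W_P$ be the complement of the trivial summand in $\R[P]$.

\begin{lem}\label{lem:rep}
If $X$ is smooth and $Y\to X$ is a connected regular cover with group $P$, then $H^\pm(Y)\cong\R[P]^{\,b_2^\pm(X)}\oplus W_P$.
\end{lem}

\begin{proof}
The dimensions agree, since $1+b_2^\pm=\frac12(\chi\pm\sigma)$ is multiplicative in covers. An element $g\neq1$ has no fixed points. So its trace on $H^2(Y;\R)$ is $-2$ by the Lefschetz formula, and its traces on $H^+$ and $H^-$ are equal by the $G$-signature theorem. Both traces are therefore $-1$, as required.
\end{proof}

\subsection{Four-manifolds with finite fundamental group}
We use three results on such manifolds.

\begin{thm}[Hambleton--Kreck {\cite[Corollary~1.5]{HK1}}]\label{thm:HK}
There are finitely many homeomorphism types of topological four-manifolds with a given finite fundamental group and a given Euler characteristic.
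\end{thm}

\begin{thm}[Kreck \cite{Kr}, see also \cite{KPT}]\label{thm:kreck}
Two smooth four-manifolds with fundamental group $G$, whose fundamental classes have the same image in $H_4(G;\Z)$, become diffeomorphic after connected sums with copies of $\cpk$ and $\cpkk$.
\end{thm}

\begin{thm}[Freedman--Quinn {\cite[Theorem~10.3]{FQ}}]\label{thm:FQ}
Let $e_1,\dots,e_k\in\pi_2(X)$ satisfy $\lambda(e_i,e_j)=\pm\delta_{ij}$, and suppose that their orthogonal complement $L$ contains an element $x$ with $h(x)^2$ odd. Then $X$ is homeomorphic to $X_0\#N_1\#\cdots\#N_k$, where $N_i$ is a copy of $\cpk$ or $\cpkk$ carrying $e_i$, and $\pi_2(X_0)=L$.
\end{thm}

The condition on self-intersection numbers in \cite{FQ} is automatic here, as $X$ is orientable. The correction in \cite{St} concerns the case in which there is no such $x$.

\subsection{The monopole map}\label{ssec:monopole}
Let a finite group $P$ act by orientation preserving isometries on a smooth four-manifold $Y$ with $b_1(Y)=0$. Suppose that a central extension $S^1\to\Gamma^\circ\to P$ acts on a spin$^c$ structure $\mathbf s$, covering this action, with $S^1$ acting by scalars. The Dirac operator of an invariant connection then has an index in the representation ring of $\Gamma^\circ$. In our case the index will be an actual representation $D$.

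Finite dimensional approximation of the Seiberg--Witten equations \cite{Fu,BF} can be carried out equivariantly, see \cite{Sz,Ba}. It gives a based $\Gamma^\circ$-map of one-point compactifications
\begin{equation}\label{eq:BF}
f\colon (D\oplus V_0\oplus U)^+\longrightarrow (H^+(Y)\oplus V_0\oplus U)^+
\end{equation}
whose restriction to $U^+$ is the inclusion. Here $S^1$ acts by scalars on the complex representations $D$ and $V_0$, and trivially on the real representations $H^+(Y)$ and $U$. If $2\dim_\C D=b_2^+(Y)+1>2$, then $SW_Y(\mathbf s)$ is the algebraic number of $S^1$-orbits in $f^{-1}(\eta)$, for $0\neq\eta\in H^+(Y)$.

\subsection{The Segal conjecture}
Let $\Gamma$ be a finite $p$-group, and let $R\neq0$ and $W$ be real representations of $\Gamma$. Denote by $M_k$ the finitely generated group of stable $\Gamma$-maps $(R^{\oplus k})^+\to W^+$. Restriction gives maps $M_{k+1}\to M_k$. The union of the spheres $(R^{\oplus k})^+$ is non-equivariantly contractible. Hence Carlsson's solution of the Segal conjecture \cite{Ca}, in the $RO(\Gamma)$-graded form of \cite{AHJM}, gives
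\begin{equation}\label{eq:segal}
\varprojlim_k\,(M_k\otimes\Z_p)=0,
\end{equation}
where $\Z_p$ denotes the $p$-adic integers. The following consequence is essentially due to Bartsch \cite{Bar}.

\begin{lem}\label{lem:BU}
Suppose that $R^\Gamma=W^\Gamma=0$. Then for some $k_0$ there is no stable $\Gamma$-map $(R^{\oplus k_0})^+\to W^+$ of degree $1$ on the $\Gamma$-fixed sets.
\end{lem}

\begin{proof}
The degree on the fixed sets defines continuous homomorphisms $M_k\otimes\Z_p\to\Z_p$, compatible with restriction. The preimages of $1$ form an inverse system of compact sets. If all of them were nonempty, then so would be their inverse limit, contradicting \eqref{eq:segal}.
\end{proof}

\section{Bounding the number of non-spherical generators}
\label{sec:gauge}

In this section $X$ is smooth and negative definite, with diagonal basis $E_1,\dots,E_b$. Every spin$^c$ Dirac operator on $X$ has non-positive index. A cover of $X$, however, can carry invariant spin$^c$ structures which do not descend to $X$, because only a central extension of the deck group acts on them. Non-spherical generators give rise to such structures with large positive index. As in Furuta's argument \cite{Fu}, the index is then bounded by a Borsuk--Ulam theorem.

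\subsection{The construction of the spin$^c$ structure}
Fix a finite $p$-group $P$, a power $q>1$ of $p$, and a class $\omega\in H^2(P;\Z/q\Z)$. Suppose we are given an epimorphism $G\to P$. Let $\pi\colon Y\to X$ be the corresponding cover and $w\in H^2(X;\Z/q\Z)$ the pull-back of $\omega$. We assume that
\begin{equation}\label{eq:assume}
w \text{ vanishes on the torsion subgroup of } H_2(X;\Z).
\end{equation}
Let $c_i\in\{0,\dots,q-1\}$ represent $w(E_i)$.

The map $\mathrm{Ext}(H_1(X),\Z)\to\mathrm{Ext}(H_1(X),\Z/q\Z)$ is onto. So by the universal coefficient theorem $w$ has a lift $c\in H^2(X;\Z)$ with $c(E_i)=c_i$. Let $S\to X$ be the circle bundle with Chern class $c$.

Identify $\Z/q\Z$ with the group $Z\subset S^1$ of $q$-th roots of unity. For a central extension $Z\to\Gamma\to P$ put
\[
\Gamma^\circ=(\Gamma\times S^1)/\{(z,z^{-1}):z\in Z\}.
\]
The map $(\gamma,s)\mapsto([\gamma],s^q)$ exhibits $\Gamma^\circ$ as a central extension of $P\times S^1$ by $Z$. Its class in
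\[
H^2(BP\times BS^1;Z)=H^2(BP;Z)\oplus H^2(BS^1;Z)
\]
has as components the class of $\Gamma$ and, up to sign, the reduction of the universal Chern class. Take $\Gamma$ to be the extension with class $\pm\omega$, with the opposite sign. Then the obstruction to lifting the principal $(P\times S^1)$-bundle $Y\times_XS$ to a principal $\Gamma^\circ$-bundle is $\pm(w-c)=0$. Note that $\Gamma$ is a finite $p$-group which does not depend on $X$.

The total space of a lift is a circle bundle over $Y$. Let $\mathcal L$ be the associated line bundle. The group $\Gamma^\circ$ acts on $\mathcal L$, covering the deck transformations, with $S^1$ acting by scalars. Moreover $q\,c_1(\mathcal L)=\pi^*c$. Choose a spin$^c$ structure $\mathbf s_0$ on $X$ whose Chern class takes the value $-1$ on every $E_i$, and define
\[
\mathbf s=\pi^*\mathbf s_0\otimes\mathcal L .
\]
With a metric pulled back from $X$, we are in the situation of Subsection~\ref{ssec:monopole}.

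\subsection{Computation of the index}
Let $R$ be the representation of $\Gamma$ induced from the inclusion $Z\subset S^1$.

\begin{lem}\label{lem:index}
The index of the Dirac operator of $\mathbf s$ is an actual representation $D$. Its character on $\Gamma$ is $t$ times the character of $R$, where
\[
t=\sum_{i=1}^b\frac{c_i(q-c_i)}{2q^2}.
\]
In particular $D$ contains $R^{\oplus\lfloor t\rfloor}$.
\end{lem}

\begin{proof}
Rationally, the Chern class of $\mathbf s$ is $\pi^*\kappa$, where $\kappa(E_i)=2c_i/q-1$. Since $\sigma(Y)=-|P|b$, the numerical index is
\[
\frac{|P|}{8}\sum_{i=1}^b\Big(1-\big(\tfrac{2c_i}{q}-1\big)^2\Big)=|P|\,t .
\]
An element $z\in Z$ acts as a scalar, so its trace on the index is $z|P|t$. An element of $\Gamma\setminus Z$ has no fixed points on $Y$, so its trace is $0$ by the equivariant index theorem. The character of $R$ takes the values $z|P|$ and $0$ on these elements. Hence each irreducible representation occurs in the index with $t$ times its multiplicity in $R$. As $t\geq0$, the lemma follows.
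\end{proof}

\begin{prop}\label{prop:weight}
Under assumption \eqref{eq:assume}, the number of indices $i$ with $w(E_i)\neq0$ is bounded by a constant depending only on $P$, $q$ and $\omega$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:rep} we have $H^+(Y)=W_P$, which has no nonzero $\Gamma$-fixed vectors. Neither do $R$, $D$ and $V_0$, since $Z$ acts on them by scalars. So the map \eqref{eq:BF} is the identity on the $\Gamma$-fixed sets. Let $k_0$ be the constant of Lemma~\ref{lem:BU} for $\Gamma$, $R$ and $W_P$. If $t\geq k_0$, then restricting $f$ from $D$ to $R^{\oplus k_0}$ contradicts that lemma. Hence $t<k_0$. Each nonzero $c_i$ contributes at least $(q-1)/2q^2$ to $t$, which gives the bound.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:nu}}
\begin{proof}[Proof of Theorem~\ref{thm:nu}]
We assume only that $H_2(G)\to H_2(G_{\mathrm{nil}})$ is injective. Suppose that $E_i$ is not spherical. Then for some prime $p$ there is a character $\chi\colon\coker h\to\Q/\Z$ of $p$-power order with $\chi(E_i)\neq0$. By \eqref{eq:hopf} we can view $\chi$ as a character of $H_2(G)$, and we extend it to a character of $H_2(G_{\mathrm{nil}})$ of $p$-power order.

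The Sylow $p$-subgroup $P$ of $G_{\mathrm{nil}}$ is a direct factor, so the extension factors through $H_2(P)$. It takes values in $\frac1q\Z/\Z$, where $q=|P|$. By the universal coefficient theorem it is given by evaluating a class $\omega\in H^2(P;\Z/q\Z)$. The pull-back $w$ of $\omega$ satisfies \eqref{eq:assume}, and $w(E_i)\neq0$.

For a given $G$ there are finitely many pairs $(P,\omega)$. Adding up the bounds of Proposition~\ref{prop:weight} gives the constant $C(G)$.
\end{proof}

\subsection{The Klein four-group}
For $G=(\Z/2\Z)^2$ the Segal conjecture can be replaced by a parity count, similar to the one used by Fang \cite{Fa}.

\begin{proof}[Proof of Theorem~\ref{thm:klein}]
Suppose that $\nu=\nu(X)>0$. Then $\coker h=H_2(G)=\Z/2\Z$. Take $P=G$ and $q=2$, and let $\omega$ be the class of the quaternion group $\Gamma=\langle\mathbf i,\mathbf j\rangle$. This class is nonzero on $H_2(G)$, since $\Gamma$ is not abelian. Thus \eqref{eq:assume} holds and $t=\nu/8$. We have $R=V\oplus V$, where $V=\C^2$ is irreducible. By Lemma~\ref{lem:index}, $\nu$ is divisible by $4$ and $D=V^{\oplus\nu/4}$.

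Write $W=W_G\cong\R^3$ and consider the restriction
\[
f_1\colon(V\oplus V_0\oplus U)^+\to(W\oplus V_0\oplus U)^+
\]
of $f$. For $0\neq\eta\in W$ the circle acts freely near the compact set $f_1^{-1}(\eta)$. Let $n\in\Z/2\Z$ be the number of orbits in this set, after an $S^1$-equivariant perturbation making $f_1$ transverse to $\eta$. We claim that $n=1$.

Choose $\eta$ on the line $W_0\subset W$ fixed by $\mathbf i$, and consider the involutions $\sigma_\pm=(\mathbf i,\pm\sqrt{-1})\in\Gamma^\circ$. Each of them fixes a complex line in $V$. So on their fixed sets $f_1$ restricts to maps of the form
\[
f_\pm\colon(\C^{a+1}\oplus U_0)^+\to(W_0\oplus\C^a\oplus U_0)^+ .
\]
These have mod $2$ orbit counts $n_\pm(\eta)$, defined in the same way as $n$.

We can make $f_1$ transverse to $\eta$ equivariantly for the group $S^1\times\langle\sigma_+\rangle$. First perturb the maps $f_\pm$. The $(-1)$-eigenspaces of $\sigma_\pm$ in the source and the target have equal dimensions, so we can next make the normal derivative invertible along the finitely many orbits in $f_\pm^{-1}(\eta)$. Near the rest of $f_1^{-1}(\eta)$ the group acts freely.

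A free $S^1$-orbit is preserved by $\sigma_+$ exactly when it is fixed pointwise by $\sigma_+$ or by $\sigma_-$. The other orbits come in pairs. Since $\mathbf j$ conjugates $\sigma_-$ to $\sigma_+$ and sends $\eta$ to $-\eta$, we get
\[
n=n_+(\eta)+n_-(\eta)=n_+(\eta)+n_+(-\eta).
\]
The last sum is $1$ by the usual wall crossing argument. Indeed, the preimage of the segment $[-\eta,\eta]$ under $f_+$ meets $U_0^+$ only at the origin. Away from the origin its quotient by $S^1$ is generically a $1$-manifold. The ends at the origin are counted by the Euler number of $\mathcal O(1)^{\oplus a}\to\mathbb{CP}^a$, which is $1$. This proves the claim.

Forgetting the group action, $f_1$ defines an element of $\pi_1^s=\Z/2\Z$, represented by the framed manifold $f_1^{-1}(\eta)$. All free orbits are equivariantly isotopic, and an equivariant framing of an orbit is determined by its value at one point. Hence every such framed orbit represents the same element. This element is the generator, as one sees from the quadratic Hopf map $\C^2\to\R^3$. Thus $f_1$ is not null-homotopic.

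If $\nu\geq8$, then $f_1$ extends over a sphere of larger dimension and is null-homotopic. So $\nu=4$ and $f_1=f$, and $SW_Y(\mathbf s)\equiv n=1\pmod 2$.
\end{proof}

\section{Splitting off spherical generators}
\label{sec:split}

A spherical class of square $\pm1$ lifts to $\pi_2(X)$, but a lift $e$ need not satisfy $\lambda(e,e)=\pm1$. In this section $G$ is any finite group, and we show that the lift can be corrected if enough other spherical classes are available. The reason is that $\lambda$ is indefinite at every nontrivial representation of $G$, even when $X$ is definite. Forms of this type were studied by Hambleton and Riehm \cite{HR} and by Hambleton and Kreck \cite{HK2}.

For each element of the finite group $H_4(G;\Z)$ realized by a smooth four-manifold with fundamental group $G$, fix one such manifold. Let $B$ be the largest second Betti number among these manifolds, and set
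\[
n=|G|,\qquad m=m(G)=B+15n^2 .
\]

\begin{prop}\label{prop:lift}
Let $X$ be a smooth four-manifold with $\pi_1(X)=G$, not necessarily definite. Suppose that $a_1,\dots,a_k,E_1,\dots,E_m\in H(X)$ are pairwise orthogonal spherical classes with $a_i^2=\pm1$ and $E_j^2=-1$. Then there are $e_i\in\pi_2(X)$ with $h(e_i)=a_i$ and $\lambda(e_i,e_j)=a_i\cdot a_j$.

Consequently $X$ is homeomorphic to the connected sum of a topological manifold $X_0$ and $k$ copies of $\cpk$ or $\cpkk$, with $H(X_0)=\langle a_1,\dots,a_k\rangle^\perp$.
\end{prop}

We construct the $e_i$ one at a time, and we may assume that $G$ is nontrivial. Suppose that $e_1,\dots,e_{i-1}$ have been found, and let $L$ be their orthogonal complement in $\pi_2(X)$. Then $\pi_2(X)=L\oplus\Lambda^{i-1}$, and $\lambda$ is nonsingular on $L$. Let $r$ and $s$ be the ranks of the positive and negative parts of $\langle a_1,\dots,a_{i-1}\rangle^\perp\subset H(X)$, so $s\geq m$. By Lemma~\ref{lem:rep}, the positive and negative parts of $L\otimes\R$ are
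\begin{equation}\label{eq:parts}
\R[G]^r\oplus W_G\qquad\text{and}\qquad\R[G]^s\oplus W_G .
\end{equation}
The next two subsections describe $L$ over $\Q$ and over $\Z_p$.

\subsection{A rational isotropic vector}
The ideal $I_\Q=I\otimes\Q$ is a ring with unit, the product of the nontrivial simple factors of $\Q[G]$.

\begin{lem}\label{lem:rational}
There are $u,v\in L\cap\ker h$ such that $\lambda(u,u)=0$ and $\lambda(u,v)$ is invertible in $I_\Q$.
\end{lem}

\begin{proof}
We use the Hasse principle in the following form \cite[Chapter~10]{Sch}. A nonsingular hermitian form of rank at least $5$ over a finite dimensional simple $\Q$-algebra with involution is isotropic, provided it is isotropic at all archimedean places.

Let $A$ be a simple factor of $I_\Q$; it is preserved by the involution. By \eqref{eq:parts}, the $A$-component of $L\otimes\Q$ is isomorphic to $A^{r+s+2}$. Write it as the orthogonal sum of a hyperbolic module, with Lagrangian $Q$, and an anisotropic module $Q'$.

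Suppose that $Q$ is isomorphic to a proper summand of $A$. Then $Q'$ contains $A^5$. At an archimedean place $\tau$, both the positive and the negative part of the $A$-component contain $A_\tau$, by \eqref{eq:parts}. Those of the hyperbolic summand are isomorphic to the smaller module $Q_\tau$. So $Q'$ is indefinite, hence isotropic, at every such place. This contradicts the Hasse principle.

Thus $Q$ contains a free module $Au_A$ of rank one. By nonsingularity there is a vector $v_A$ in the $A$-component with $\lambda(u_A,v_A)=1_A$. Take for $u$ and $v$ suitable integer multiples of $\sum_Au_A$ and $\sum_Av_A$.
\end{proof}

\subsection{Hyperbolic pairs over the $p$-adic integers}
Write $L_p=L\otimes\Z_p$ and $\Lambda_p=\Z_p[G]$. A \emph{hyperbolic pair} is a pair $z,z'$ with $\lambda(z,z)=\lambda(z',z')=0$ and $\lambda(z,z')=1$.

\begin{lem}\label{lem:local}
For every prime $p$ and all $u,x\in L$, there are $n$ mutually orthogonal hyperbolic pairs in $L_p$ which are orthogonal to $u$ and $x$.
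\end{lem}

\begin{proof}
By Theorem~\ref{thm:kreck}, the module $L$ is stably isomorphic to $\pi_2(M)$, where $M$ is one of the manifolds fixed above. Comparing ranks and using the Krull--Schmidt theorem over $\Lambda_p$, we get
\[
L_p\cong(\pi_2(M)\otimes\Z_p)\oplus\Lambda_p^{\,d},\qquad d=r+s-b_2(M)\geq15n^2 .
\]
Let $f_1,\dots,f_d$ be a basis of the free summand. By nonsingularity there are $f_j^*\in L_p$ with $\lambda(f_j,f_l^*)=\delta_{jl}$.

We find the pairs successively. Let $\mathcal Y$ consist of $u$, $x$, a characteristic vector of the unimodular $\Z$-lattice $L$, and the pairs already found. Then $|\mathcal Y|\leq 2n+3$. Let $T\subset\Z_p^d$ be the set of those $(t_j)$ for which $\sum t_jf_j$ is $\lambda$-orthogonal to $\mathcal Y$. Define $T'$ in the same way using the $f_j^*$.

Both $T$ and $T'$ are direct summands of corank at most $n(2n+3)$. Hence the dot product $T\times T'\to\Z_p$ has rank at least
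\[
d-2n(2n+3)>2n(n+1)
\]
modulo $p$. So there are perfectly paired summands $T_0\subset T$ and $T_0'\subset T'$ of rank greater than $2n(n+1)$.

For $z=\sum t_jf_j$, the equation $\lambda(z,z)=0$ is a system of $n$ quadratic forms on $T_0$. By Leep's theorem \cite{Le}, $n$ quadratic forms over $\Q_p$ in more than $2n(n+1)$ variables have a nontrivial common zero. Choose a primitive zero $(t_j)\in T_0$, and choose $(t_j')\in T_0'$ with $\sum t_jt_j'=1$. Then $z''=\sum t'_jf_j^*$ satisfies $\lambda(z,z'')=1$.

The coefficient of $1$ in $\lambda(z'',z'')$ lies in $2\Z_p$, because $z''$ is orthogonal to a characteristic vector. The coefficients of the elements of order two lie in $2\Z_p$ by \eqref{eq:wall}. Hence $\lambda(z'',z'')=\tr\beta$ for some $\beta\in\Lambda_p$. Now $z$ and $z'=z''-\beta z$ form a hyperbolic pair orthogonal to $\mathcal Y$.
\end{proof}

\subsection{Correcting the lift}
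\begin{proof}[Proof of Proposition~\ref{prop:lift}]
Put $J=\tr I$ and $J'=\tr(I^2)$. The group $J$ is spanned by the elements
\[
d_g=\tr(1-g)=(1-g)(1-g^{-1}).
\]
Since $2d_g=\tr d_g$, we have $2J\subset J'$. For $x\in L$ let $\delta(x)=\lambda(x,x)-h(x)^2$, which lies in $J$ by \eqref{eq:wall}. We need an element $x\in L$ with $h(x)=a_i$ and $\delta(x)=0$.

The classes $a_i,E_1,\dots,E_m$ are spherical and orthogonal to $a_1,\dots,a_{i-1}$. So projecting their lifts orthogonally to $L$ does not change the images under $h$. We obtain a lift $x\in L$ of $a_i$, and lifts $x_g\in L$ ($g\in G$) of $n$ distinct classes $E_j$. We modify $x$ in four steps, each time by an element of $L\cap\ker h$.

\emph{Step 1.} Write $\delta(x)\equiv\sum_{g\in \mathcal S}d_g \pmod{2J}$ for a subset $\mathcal S\subset G$, and replace $x$ by $x+\sum_{g\in \mathcal S}(1-g)x_g$. Since $\lambda(x_g,x)\in I$, all cross terms in the new value of $\lambda(x,x)$ lie in $J'$. Since $\lambda(x_g,x_g)\in-1+J$, the square of $(1-g)x_g$ lies in $-d_g+J'$. So now $\delta(x)\in J'$.

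\emph{Step 2.} Let $u,v$ be as in Lemma~\ref{lem:rational}, and replace $x$ by $x+2lv$ with $l\in\Z$. This changes $\delta(x)$ by an element of $2J$, so we still have $\delta(x)\in J'$. For all but finitely many $l$ the element $\theta=\lambda(u,x)\in I$ is now invertible in $I_\Q$. Fix such an $l$, and an integer $N\geq1$ with $NI\subset I\theta$.

\emph{Step 3.} Let $K\subset L$ be the orthogonal complement of $u$ and $x$. As $\delta(x)\in J'$, there are $s_g\in I$ with
\[
-\delta(x)=\tr\sum_{g\in G}(1-g)\bar s_g .
\]
For each prime $p$ dividing $N$, Lemma~\ref{lem:local} provides mutually orthogonal hyperbolic pairs $z_g,z_g'$ ($g\in G$) in $K\otimes\Z_p$. The element
\[
y_p=\sum_{g\in G}\big((1-g)z_g+s_gz_g'\big)\in IK\otimes\Z_p
\]
satisfies $\lambda(y_p,y_p)=-\delta(x)$. Choose $y\in IK$ congruent to each $y_p$ modulo $N(IK\otimes\Z_p)$. By \eqref{eq:wall}, the map $y\mapsto\lambda(y,y)$ is a quadratic map from $IK$ to $J$. Therefore $\lambda(y,y)\equiv-\delta(x)\pmod{NJ}$.

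Replace $x$ by $x+y$. Then $\delta(x)\in NJ$, and we still have $\lambda(u,x)=\theta$.

\emph{Step 4.} By the choice of $N$ there is a $\beta\in I$ with $\delta(x)=-\tr(\beta\theta)$. Since $\lambda(u,u)=0$, we get
\[
\delta(x+\beta u)=\delta(x)+\tr(\beta\theta)=0 .
\]
We set $e_i=x+\beta u$, which completes the induction.

The orthogonal complement of $e_1,\dots,e_k$ contains a lift of $E_1$. So Theorem~\ref{thm:FQ} applies and gives the connected sum decomposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
If at most $m$ of the diagonal generators are spherical, take $X_0=X$. Otherwise set aside $m$ spherical generators, and apply Proposition~\ref{prop:lift} with the remaining spherical ones as the classes $a_i$.
\end{proof}

\subsection{Topological examples and the proof of the main theorem}
\begin{proof}[Proof of Theorem~\ref{thm:top}]
Let $K$ be a compact spin four-dimensional $2$-handlebody with fundamental group $G$, and let $M=\partial(K\times[0,1])$. The map $H_2(M)\to H_2(G)$ factors through the torsion-free group $H_2(K)$. So $\coker h=H_2(G)\neq0$ by \eqref{eq:hopf}.

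The kernel of $H(M)\to H_2(K)$ is a Lagrangian summand of the even lattice $H(M)$, and it consists of spherical classes. Hence $H(M)$ is an orthogonal sum of hyperbolic planes $\langle\alpha_i,\beta_i\rangle$, with $\alpha_i^2=\beta_i^2=0$ and $\alpha_i\cdot\beta_i=1$, in which all $\beta_i$ are spherical. At least one $\alpha_i$, say $\alpha_1$, is not spherical.

Let $l$ be a positive multiple of $|G|$. For each $i$ blow up $M$ at $2l-1$ points, with exceptional classes $e_{ij}$, and then blow up at $m$ further points. The classes
\[
a_i=l\alpha_i+\beta_i+\sum_{j=1}^{2l-1}e_{ij},\qquad F_{i0}=a_i-\alpha_i,\qquad F_{ij}=\alpha_i+e_{ij}\quad(1\leq j<2l)
\]
are pairwise orthogonal, with $a_i^2=1$ and $F_{ij}^2=-1$. Together with the last $m$ exceptional classes they form a basis. Each $a_i$ is spherical, since $l$ annihilates $\coker h$. None of the $2l$ classes $F_{1j}$ is spherical.

By Proposition~\ref{prop:lift} we can split off a copy of $\cpk$ for each $a_i$. The remaining summand $X_0$ has fundamental group $G$, a diagonal negative definite form, and $\nu(X_0)\geq2l$. Its Kirby--Siebenmann invariant vanishes by additivity.
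\end{proof}

It remains to put the two halves together.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorems~\ref{thm:nu} and~\ref{thm:split}, every manifold as in the statement is homeomorphic to $X_0\#k\cpkk$, where $X_0$ is a negative definite topological manifold with fundamental group $G$ and $b_2(X_0)\leq C(G)+m(G)$. By Theorem~\ref{thm:HK} there are finitely many such $X_0$ up to homeomorphism. For each one that has a smoothable blow-up, take the least $k\geq0$ for which $X_0\#k\cpkk$ is smoothable, and choose a smooth structure on it. These smooth manifolds form the required list.
\end{proof}

\end{document}
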